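\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\W}{\overline{\mathcal W}{}}
\newcommand{\R}{\overline R{}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bB}{\mathbf B}
\newcommand{\hB}{\widehat{\mathbf B}}
\newcommand{\bC}{\mathbf C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
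\newcommand{\bc}{\mathbf c}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\mathsf m}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Crystals via slices for Borcherds--Cartan matrices]
{Integrable crystals and restriction to Levi via generalized slices for arbitrary Borcherds--Cartan matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach generalized slices $\W^\la_\mu$ to any Borcherds--Cartan matrix. The matrix may have imaginary simple roots and need not be symmetrizable. We prove that the half-dimensional components of the repelling sets which flow to the points $z^\mu$ form the closed family of highest weight crystals, and that multiplication of slices induces the retractions $\bB(\la)\otimes\bB(\la')\to\bB(\la+\la')\cup\{0\}$. For every generalized Cartan matrix these components form a perfect basis of an integrable module, in which the Chevalley generators have nonnegative integer matrices. Hyperbolic localization of IC sheaves describes restriction to all Levi subalgebras if and only if the matrix is symmetrizable.
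\end{abstract}
\maketitle

\section{Introduction}
We first review the results in finite type that we are going to extend.

\subsection{Generalized slices}
Let $G$ be a complex reductive group. Mirkovi\'c--Vilonen cycles \cite{MV} give bases of the irreducible representations of $\check G$, and Braverman and Gaitsgory \cite{BG} made them into a closed family of crystals. Krylov \cite[Theorem 3.1]{Kr} identified these cycles with the top-dimensional components of the repellents in the generalized slices $\W^\la_\mu$ of \cite{BFN2}. He showed that multiplication of slices induces the retractions of crystals. He also described restriction to a Levi subgroup by hyperbolic localization on slices \cite[Theorem 3.3]{Kr}. His proofs pass through the affine Grassmannian.

\subsection{Beyond finite type}
Coulomb branches provide slices for symmetric Kac--Moody algebras \cite{BFN1,BFN2} and for symmetrizable ones \cite{NW}. These papers conjecture a geometric Satake correspondence, which Nakajima \cite{Na} established in affine type $A$. A different version of Mirkovi\'c--Vilonen cycles for Kac--Moody groups appears in \cite{GR}.

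The closed family of crystals exists in much greater generality. Extending Littelmann's path model \cite{Li}, Joseph and Lamprou \cite{JL} constructed it for every Borcherds--Cartan matrix. For symmetric matrices with even diagonal it has a realization by quiver varieties \cite{KKS}.

\subsection{Crystals}
We define slices for all Borcherds--Cartan matrices and prove the theorem on crystals and multiplication in this whole range (Theorem~\ref{A}).

A new phenomenon occurs when the matrix is not symmetrizable. The torus may have curves of fixed points, and the repellent of $z^\mu$ may have too many top-dimensional components. We show that the superfluous ones are exactly those which deform within the full repelling set. This leads to a statement that is uniform in the matrix.

Two limitations should be noted. We construct the product of slices only at generic points of the components in the first factor, which is all that the retraction involves. We also say nothing about components of dimension less than half the dimension of the slice.

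\subsection{Restriction to Levi}
Theorem~\ref{C} extends \cite[Theorem 3.3]{Kr} to all symmetrizable Borcherds algebras. This covers the Coulomb branches of all quivers, with or without edge loops. The theorem also shows that the statement fails for every non-symmetrizable matrix.

\subsection{Applications}
For any generalized Cartan matrix we let the Chevalley generators act on the components by taking divisors of regular functions (Theorem~\ref{B}). This gives perfect bases, in the sense of \cite{BK}, with nonnegative structure constants. To our knowledge, no perfect bases were available for non-symmetrizable Kac--Moody algebras.

\subsection{Sources of the methods}
The description of a slice in codimension one and its degeneration follow \cite{BFN1}. The lattices in Proposition~\ref{lead} adapt \cite{NW}, and the maps $\delta$ that add a defect were studied for Coulomb branches in \cite{MW}. Reduction to rank one comes from \cite{BG}, and the use of two crystal structures from \cite{KS,BFG}. The relation between crystal operators and multiplication was suggested in \cite[\S3]{BFN2}. In finite type, Lemma~\ref{bdry}(1) goes back to \cite{KPW}, and the description of $e_i$ by boundary divisors can be found in \cite{BKK}. Combining factorization with hyperbolic localization is the strategy of \cite{Na}. Replacing an imaginary root by many real ones was used for paths in \cite{Is}.

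\subsection{List of notations}
$\W^\la_\mu$ is the slice, of dimension $2r$. Its central fibre is $\CF^\la_\mu$ and its repelling set is $\R^\la_\mu$. We use three sets $\bB(\la)\subset\hB(\la)\subset\bC(\la)$ of components of the central fibres; see \S\ref{rep}. Indices $\la,\mu$ are omitted when they are clear. Sheaves have rational coefficients.

\subsection{Organization of the paper}
Section~\ref{defs} constructs the slices and Section~\ref{main} states the theorems. Section~\ref{rankone} contains the main tool, a substitute for the action of $SL_2(\BC[[z]])$ on the affine Grassmannian. Theorem~\ref{A} is proved in Sections~\ref{closed} and~\ref{rigid}, Theorem~\ref{B} in Section~\ref{lie}, and Theorem~\ref{C} in Section~\ref{levi}.

\section{Definitions}\label{defs}

\subsection{Cartan data}
A \emph{Borcherds--Cartan matrix} is an integer matrix $(c_{ij})_{i,j\in I}$, with $I$ finite, such that $c_{ij}\le0$ for $i\ne j$, $c_{ij}=0$ iff $c_{ji}=0$, and either $c_{ii}=2$ ($i$ is \emph{real}) or $c_{ii}\le0$ ($i$ is \emph{imaginary}). It is a \emph{generalized Cartan matrix} if all $i$ are real. It is \emph{symmetrizable} if $d_ic_{ij}=d_jc_{ji}$ for some positive integers $d_i$.

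Fix a weight lattice $\Lambda$ containing fundamental weights, with linearly independent simple roots $\al_i$ and coroots $\check\al_i$ satisfying $\langle\check\al_i,\al_j\rangle=c_{ij}$. Put $\mu_i=\langle\check\al_i,\mu\rangle$. The letters $\la,\la'$ denote dominant weights. Until \S\ref{imag} all $i$ are real.

\subsection{Generalized slices}
Let $\al=\la-\mu=\sum v_i\al_i$ with $v_i\ge0$, and put $r=\sum v_i$. Take $r$ indices, of which $v_i$ have colour $i$; we write $a\in i$. The group $\fS=\prod S_{v_i}$ permutes them. For distinct $a\in i$, $b\in j$ put $k_{ab}=-c_{ij}$, and put $\la_a=\la_i$. Take variables $w_a,y_a$ and define $x_a$ by
\begin{equation}\label{xy}
x_ay_a=-w_a^{\la_a}\prod_{b\ne a}(w_a-w_b)^{k_{ab}}.
\end{equation}
Define polynomials in $z$ by
\[
A_i=\prod_{a\in i}(z-w_a),\quad \frac{B_i}{A_i}=\sum_{a\in i}\frac{x_a}{z-w_a},\quad
\frac{C_i}{A_i}=\sum_{a\in i}\frac{y_a}{z-w_a},\quad \Delta_i=z^{\la_i}\prod_{j\ne i}A_j^{-c_{ij}}.
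\]
By \eqref{xy} there is a polynomial $D_i$ such that $M_i=\left(\begin{smallmatrix}D_i&B_i\\C_i&A_i\end{smallmatrix}\right)$ has determinant $\Delta_i$. A polynomial matrix of this shape is \emph{reduced} if $A$ is monic and $\deg B,\deg C<\deg A$.

The hyperplanes $w_a=0$ and $w_a=w_b$ are called \emph{walls}. Consider $\fS$-invariant Laurent polynomials in $y$ whose coefficients are rational functions of $w$, regular off the walls. Let $\CA=\CA^\la_\mu$ consist of those which have no pole:
\begin{itemize}
\item[(a)] along $w_a=0$, when written in terms of $y_a$, and also in terms of $x_a$;
\item[(b)] along $w_a=w_b$ for different colours, when written in terms of $(y_a,x_b)$, and also in terms of $(x_a,y_b)$;
\item[(c)] along $w_a=w_b$ for $a,b\in i$, when written in terms of the coefficients of $A_i,C_i$.
\end{itemize}
The \emph{generalized slice} is $\W^\la_\mu=\Spec\CA$. It maps to $\BA^{(\al)}=\Spec\BC[w]^\fS$. The slice $\W^\la_\la$ is a point, denoted $\one_\la$, and we put $\one=\one_0$.

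Since $B_iC_i\equiv-\Delta_i \pmod{A_i}$, one can use $B_i$ instead of $C_i$ in (c). Hence $x\leftrightarrow y$ is an involution of $\W$. The coefficients of $M_i$ lie in $\CA$. In particular so do $\sx_i=\sum_{a\in i}x_a$ and $\sy_i=\sum_{a\in i}y_a$.

Order the colours, and order the indices compatibly. Call $\ga\in\BZ^r$ \emph{dominant} if it is weakly decreasing on each colour. For such $\ga$ put
\[
\sm_\ga=y^\ga\prod_aw_a^{\la_a\max(0,-\ga_a)}\prod_{a<b}(w_a-w_b)^{n_{ab}},
\]
where $n_{ab}=2\min(\ga_a,\ga_b)$ for equal colours and $n_{ab}=-\min(k_{ab}\ga_a,k_{ba}\ga_b)$ otherwise. Filter $\CA$ by giving $y^\ga$ the degree $\sum(\ga_a-\ga_b)$, summed over pairs $a<b$ of equal colour. The filtration is nonnegative by $\fS$-invariance.

\begin{Prop}\label{lead}
We have $\gr\CA=\bigoplus_{\ga\ \mathrm{dominant}}\BC[w]^{\fS_\ga}\sm_\ga$. Each $\phi\,\sm_\ga$ is the symbol of an element of $\CA$ whose exponents lie in the convex hull of $\fS\ga$.
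\end{Prop}

\begin{proof}
For $a\in i$ put $u_a=C_i(w_a)\prod_{j<i}A_j(w_a)^{c_{ij}}$. Let $\CA_0$ be the ring of functions on the variety of tuples $(A_i,U_i)_{i\in I}$ with $U_i\in(\BC[z]/A_i)^\times$, where $u_a=U_i(w_a)$. Membership in $\CA_0$ amounts to (c) and the first conditions in (a) and (b), with $a<b$. So $\CA$ consists of the elements of $\CA_0$ in which the coefficient of each $u^\ga$ is divisible by
\[
E_\ga=\prod_a w_a^{\la_a\max(0,-\ga_a)}\prod_{a<b\text{ of different colours}}(w_a-w_b)^{\max(0,\,k_{ba}\ga_b-k_{ab}\ga_a)}.
\]
Let $H=\prod GL_{v_i}$. By \cite{BFM} and \cite[Theorem 3.1]{BFN2}, $\CA_0$ is the equivariant homology $H^H_*(\Gr_H)$, and the expansion in the $u^\ga$ is the expansion in torus fixed points. The Schubert filtration shows that $\gr\CA_0$ is the sum of the spaces $\BC[w]^{\fS_\ga}u^\ga/e(T_\ga\Gr^\ga_H)$. As $E_\ga u^\ga/e(T_\ga\Gr_H^\ga)=\pm\sm_\ga$, we obtain the inclusion $\subset$.

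For a tuple of lattices $L=(L_i)\in\Gr_H$ put
\[
N(L)=\bigoplus_iL_i^{\oplus\la_i}\oplus\bigoplus_{i<j,\ c_{ij}\ne0}L_i(t^{-c_{ij}})\otimes_{\BC[[t]]}L_j(t^{-c_{ji}})^*,
\]
where $L(t^k)$ is the pullback under $z=t^k$. Let $K(L)=N(L)\cap N(L^0)$, with $L^0$ the standard tuple. The spaces $N(L)/K(L)$ form a vector bundle on each orbit. At the fixed point $\ga'$ its Euler class is $E_{\ga'}$.

Choose an $H$-equivariant resolution $X$ of $\overline{\Gr}{}^\ga_H$, bijective over the open orbit, to which both the projection $\Gr_H^\ga\to H/P_\ga$ and the subbundle $K\subset N$ extend. The extension $\tilde K$ satisfies $\tilde K\subset K(L)$ at every point. Regard $\phi\in\BC[w]^{\fS_\ga}$ as a class on $H/P_\ga$, and push $\phi\, e(N/\tilde K)\cap[X]$ forward to $\Gr_H$. The result lies in $\CA_0$, has symbol $\pm\phi\,\sm_\ga$, and has the required exponents. Its coefficient of $u^{\ga'}$ is a localization integral over the fixed locus above $\ga'$. There $e(N/\tilde K)=E_{\ga'}\,e(K/\tilde K)$. The denominators are nonzero elements of the root lattice of $H$, so they are prime to $E_{\ga'}$. Hence the element lies in $\CA$.
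\end{proof}

\subsection{Degeneration}\label{deg}
The hyperplanes $k_{ab}\ga_a=k_{ba}\ga_b$ (for $k_{ab}>0$) and $\ga_a=0$ (for $\la_a>0$) cut the dominant cone into finitely many closed \emph{chambers}. If $\ga,\ga'$ lie in one chamber then $\sm_\ga\sm_{\ga'}=\sm_{\ga+\ga'}$. Otherwise the product is $\sm_{\ga+\ga'}$ times a polynomial vanishing at $0$. Thus $\gr\CA$ and $\CA$ are finitely generated algebras, free over $\BC[w]^\fS$. The ring $\CA$ is normal because it is cut out by valuations. So $\W$ is a normal affine variety of dimension $2r$, and its \emph{central fibre} $\CF^\la_\mu=\{w=0\}$ has pure dimension $r$.

If $\phi(0)=0$, then $\phi\,\sm_\ga$ is nilpotent on the central fibre of $\Spec\gr\CA$. That fibre is therefore the union of the affine toric varieties of the chambers. A closed subvariety $Y$ degenerates to $Y_0=\Spec\gr\BC[Y]$. This has the same dimension as $Y$, and is equidimensional if $Y$ is irreducible. A function whose symbol does not vanish on $Y_0$ does not vanish on $Y$. For a component $Y$ of the central fibre, $Y_0$ is a union of the toric varieties of some chambers; we call these the \emph{chambers of $Y$}.

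All this applies equally to the subalgebra of elements that are polynomial in the $y_a$, or in the $x_a$, of some chosen colours. One intersects the dominant cone with the corresponding orthant.

\subsection{Charts and factorization}\label{charts}
Conditions (a)--(c) are \'etale local on $\BA^{(\al)}$. They are unchanged if the $y_a$, $a\in i$, are multiplied by $\phi_i(w_a)$ with $\phi_i$ nonvanishing. Hence the identity in the coordinates $(w,x)$ gives an \'etale \emph{factorization map}
\[
\W^\la_{\la-\al'}\times\W^0_{-\al''}\supset U\longrightarrow\W^\la_{\la-\al'-\al''}.
\]
Here $U$ is the locus where the $w''$ are nonzero and different from the $w'$. The map is a base change of the addition of divisors.

Over the points lying on a single wall, $\W$ has a toric local model in cases (a), (b), and equals $\Spec\CA_0$ in case (c). The coordinate systems in (a)--(c) are open charts there, if we require the listed $x,y$ to be nonzero and $A_i,C_i$ to be coprime. Let $\W^\bullet$ be the union of these charts and the locus off the walls. By flatness its complement has codimension at least two. On $\W^\bullet$ we have $M_i(\zeta)\ne0$ for all $\zeta\in\BC$.

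\subsection{Zastava}\label{zas}
Let $\CA^x,\CA^y\subset\CA$ be the subalgebras of elements polynomial in all $x_a$, respectively all $y_a$. They do not depend on $\la$. Split $\ga=\ga_++\ga_-$ into its positive and negative parts. Then $\sm_\ga=\sm_{\ga_+}\sm_{\ga_-}$, and $\BC[w]^{\fS_\ga}$ is generated by the two rings $\BC[w]^{\fS_{\ga_\pm}}$. Therefore
\begin{equation}\label{tri}
\CA=\CA^x\cdot\CA^y.
\end{equation}
Put $Z^\al=\Spec\CA^x$ and let $q\colon\W^\la_\mu\to Z^\al$ be the natural map. The elements of positive degree in $x$ cut out the \emph{zero section} $\BA^{(\al)}\subset Z^\al$.

Adding an index $c\in j$ with $x_c=0$ and arbitrary $w_c$ defines a morphism $\delta\colon Z^\al\times\BA^1\to Z^{\al+\al_j}$. Indeed, conditions (a), (b) are imposed monomial by monomial, and they allow no pole involving $w_c$ in a monomial free of $x_c$. Away from these walls, $\CA^x$ consists of regular functions of the $(A_i,B_i)$, and $\delta$ multiplies $(A_j,B_j)$ by $z-w_c$. For fixed $w_c$, the map $\delta^*$ is surjective by Proposition~\ref{lead}. In particular \emph{$\delta(\zeta,w_c)$ lies in the zero section if and only if $\zeta$ does.}

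\subsection{Repellents}\label{rep}
The torus $T=(\BC^*)^I$ acts by $x_a\mapsto t_ix_a$, $y_a\mapsto t_i^{-1}y_a$ for $a\in i$. For $J\subset I$ let $\chi_J(t)\in T$ have coordinates $1$ on $J$ and $t$ elsewhere. The \emph{repelling set} is
\[
\R^\la_\mu=\{p\in\W^\la_\mu\mid \lim_{t\to\infty}\chi_\emptyset(t)p\text{ exists}\}.
\]
By \eqref{tri} it is the preimage of the zero section under $q$. Again by \eqref{tri}, $\CF^\la_\mu$ contains at most one $\chi_\emptyset$-fixed point. We denote it by $z^\mu$; its repellent is $\R^\la_\mu\cap\CF^\la_\mu$. Define:
\begin{itemize}
\item $\bC(\la)_\mu$, the set of irreducible components of $\CF^\la_\mu$;
\item $\hB(\la)_\mu\subset\bC(\la)_\mu$, those contained in $\R^\la_\mu$;
\item $\bB(\la)_\mu\subset\hB(\la)_\mu$, those which are irreducible components of $\R^\la_\mu$.
\end{itemize}
Thus \emph{$\bB(\la)_\mu$ is the set of $r$-dimensional irreducible components of $\R^\la_\mu$ that flow to $z^\mu$.} Omitting $\mu$ means taking the union over all $\mu$.

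\subsection{Multiplication of slices}\label{mult}
The identity in the coordinates $(w,y)$ is a $T$-equivariant morphism $z^\la\colon\W^{\la'}_{\mu'}\to\W^{\la+\la'}_{\la+\mu'}$, called the \emph{shift}.

Let $\CZ^n$ be the variety of reduced matrices of determinant $1$ with $\deg A=n$. Its subvariety $\CF^n=\{A=z^n\}$ is irreducible of dimension $n$. For $h\in\CZ^n$ and a colour $i$ define two rational maps $\W^\la_\mu\dashrightarrow\W^\la_{\mu-n\al_i}$:
\begin{itemize}
\item $p\mapsto h\cdot_ip$ replaces $\binom{B_i}{A_i}$ by $h\binom{B_i}{A_i}$ and keeps $(C_j,A_j)$ for $j\ne i$;
\item $p\mapsto p\cdot_ih$ replaces $(C_i,A_i)$ by $(C_i,A_i)h$ and keeps $(B_j,A_j)$ for $j\ne i$.
\end{itemize}
We show in Lemma~\ref{mprop} that they are morphisms.

Given colours $i_1,\dots,i_k$ and $\bh\in\CF^{n_1}\times\dots\times\CF^{n_k}$, put $\bh p=h_1\cdot_{i_1}(\cdots(h_k\cdot_{i_k}p))$. The sequence $(i_l,n_l)$ is a \emph{presentation} of $\bb\in\bB(\la)$ if $B_{i_l}$ vanishes at all points $h_{l+1}\cdots h_k\one$ for each $l$, and $\bh\mapsto z^\la\bh\one$ is birational onto $\bb$. A presentation of $\bb\in\bB(\la)_\mu$ defines the \emph{multiplication}
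\[
\kappa\colon\bb\times\W^{\la'}_{\mu'}\dashrightarrow\W^{\la+\la'}_{\mu+\mu'},\qquad \kappa(z^\la\bh\one,\,p)=z^\la\bh p.
\]

\subsection{Imaginary simple roots}\label{imag}
For a general matrix, replace each imaginary $i$ by sufficiently many copies. Define a generalized Cartan matrix on the new index set by letting the entry between distinct elements over $i$ and $j$ be $c_{ij}$, even if $i=j$. It is symmetrizable if $(c_{ij})$ is. Lift $\la$ by giving each copy the value $\la_i$, and lift $v_i\al_i$ to a sum of $v_i$ distinct copies.

We define $\W^\la_\mu$ as the quotient of the resulting slice by $\Sigma=\prod_{i\text{ imaginary}}S_{v_i}$. The notions of \S\ref{rep} and factorization pass to the quotient, and $\bB(\la)_\mu$ is the set of $\Sigma$-orbits in the corresponding set upstairs. To multiply two components, lift them using disjoint sets of copies, multiply, and project. A presentation means a presentation of a lift.

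\begin{Rem}
The following comparison is not used in the proofs. For a symmetric matrix with even diagonal, $\W^\la_\mu$ is the Coulomb branch of the quiver with $1-c_{ii}/2$ loops at $i$. In finite type it is the Coulomb branch of \cite{NW} for the transposed matrix. In both cases the two varieties are normal, flat over $\BA^{(\al)}$, and have the same local models along the walls. So in finite type we recover the slices of \cite{Kr}, by \cite[Theorem 3.10]{BFN2} and \cite[\S4]{NW}.

In the matrix description of \cite[\S7]{Kr}, the shift and $h\cdot_i$ are left multiplications by $z^\la$ and $h$, followed by reduction modulo $U[z]$ on the left and $U_-[z]$ on the right. For $p$ in the repellent the corrections from $U[z]$ do not depend on $p$. Hence $\kappa(g,p)$ is the product of $g$ with a $U_-[z]$-translate of $p$. This group preserves Mirkovi\'c--Vilonen cycles, so our products of components are those of \cite{Kr}.
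\end{Rem}

\subsection{Crystals}\label{crys}
We use the tensor convention of \cite{Kr}. The operator $\tf_i$ acts on the first factor of $b\otimes b'$ if $\ve_i(b)\ge\varphi_i(b')$, and on the second otherwise. For real $i$, the operator $\te_i$ acts on the first factor iff $\ve_i(b)>\varphi_i(b')$, and
\begin{equation}\label{eps}
\ve_i(b\otimes b')=\max\bigl(\ve_i(b'),\ \ve_i(b)-\wt(b')_i\bigr).
\end{equation}
Always $\varphi_i=\ve_i+\wt_i$, and $\te_i$ is the partial inverse of $\tf_i$. A crystal is \emph{normal} if $\ve_i,\varphi_i$ are the distances to the ends of the $i$-string for real $i$, while for imaginary $i$ we have $\ve_i=0$, and $\tf_ib\ne0$ iff $\wt(b)_i>0$.

A \emph{retraction} $B\to B'\cup\{0\}$ is an isomorphism from a union of connected components of $B$ onto $B'$, extended by zero. A family of normal highest weight crystals $B(\la)$ is \emph{closed} if there are retractions $B(\la)\otimes B(\la')\to B(\la+\la')\cup\{0\}$. We use the following results of \cite{JL}, valid for any Borcherds--Cartan matrix: the path crystals form a closed family, a closed family is unique up to isomorphism, and its characters are given by the Weyl--Kac--Borcherds formula.

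\section{Main theorems}\label{main}

\begin{Thm}\label{A}
Let $(c_{ij})$ be any Borcherds--Cartan matrix.

(1) The set $\bB(\la)$ is a normal crystal of highest weight $\la$. If the matrix is symmetrizable, then $\R^\la_\mu\subset\CF^\la_\mu$, so $\bB(\la)_\mu$ consists of all $r$-dimensional components of the repellent of $z^\mu$.

(2) Every $\bb\in\bB(\la)$ has a presentation, and $\kappa$ maps $\bb\times\R^{\la'}_{\mu'}$ to the repelling set. Let $\bp(\bb\otimes\bb')$ be the closure of $\kappa(\bb\times\bb')$ if this has dimension $\dim\bb+\dim\bb'$, and $0$ otherwise. Then $\bp$ does not depend on the presentations, and it is a retraction
\[
\bB(\la)\otimes\bB(\la')\longrightarrow\bB(\la+\la')\cup\{0\}.
\]
Thus the $\bB(\la)$ form the closed family, and are isomorphic to the path crystals.
\end{Thm}

\subsection{Examples}
For the matrix $(0)$ and $\la_1=\ell>0$, the slice is the $r$-th symmetric power of the surface $xy=-w^\ell$. The repelling set is $S^r\BA^1$.

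Now let $I=\{1,2,3\}$ be real, with $c_{12}=-2$ and all other off-diagonal entries $-1$. Take all $\la_i>0$ and $\la-\mu=\al_1+\al_2+\al_3$. Here $\CA=\gr\CA$. The planes $2\ga_1=\ga_2$, $\ga_2=\ga_3$, $\ga_3=\ga_1$ cut the positive octant into seven chambers, so the repellent of $z^\mu$ has seven components. The one given by $\ga_1\le\ga_3\le\ga_2\le2\ga_1$ lies in a four-dimensional component of $\R^\la_\mu$, over the line $w_1=w_2=w_3$. The other six form $\bB(\la)_\mu$.

\medskip
For a generalized Cartan matrix let $\fg$ be the Lie algebra with the Chevalley--Serre presentation. Let $V^{\max}(\la)$ be its largest integrable module of highest weight $\la$.

\begin{Thm}\label{B}
For any generalized Cartan matrix, the vector space with basis $\bB(\la)$ is a $\fg$-module isomorphic to the contragredient dual of $V^{\max}(\la)$. The matrix coefficients of $e_i$ and $f_i$ are orders of vanishing of regular functions, hence nonnegative integers. The basis is perfect:
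\[
e_i\bb\in\ve_i(\bb)\,\te_i\bb+\operatorname{span}\{\bb'\mid\ve_i(\bb')<\ve_i(\bb)-1\}.
\]
\end{Thm}

For $J\subset I$ let $\R_J$ be the repelling set of $\chi_J$. It comes with the inclusion and the limit map
\[
\W^\la_\mu\xleftarrow{\ \iota\ }\R_J\xrightarrow{\ \pi\ }(\W^\la_\mu)^{\chi_J}.
\]
Write $\W^\nu_{\mu,J}$ for the slices of the submatrix indexed by $J$. If the matrix is symmetrizable, let $V(\la)$ be the irreducible module over the Borcherds algebra, and $n_\nu$ the multiplicity in it of the irreducible module $V_J(\nu)$ over the Levi subalgebra.

\begin{Thm}\label{C}
(1) Let $(c_{ij})$ be a symmetrizable Borcherds--Cartan matrix. Then $\pi_*\iota^!\IC(\W^\la_\mu)$ is perverse, and
\[
\pi_*\iota^!\IC(\W^\la_\mu)\simeq\bigoplus_\nu(\imath_\nu)_*\IC(\W^\nu_{\mu,J})^{\oplus n_\nu}.
\]
The sum is over all $\nu\in\mu+\sum_{j\in J}\BZ_{\ge0}\al_j$ with $n_\nu\ne0$. The morphisms $\imath_\nu\colon\W^\nu_{\mu,J}\to(\W^\la_\mu)^{\chi_J}$ are finite and birational onto their images. They are closed embeddings if all $i$ are real.

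(2) If the matrix is not symmetrizable, then for $J=\emptyset$, $\la=0$ and some $\mu$ the complex $\pi_*\iota^!\IC(\W^\la_\mu)$ is not perverse.
\end{Thm}

\section{Reduction to rank one}\label{rankone}
From here to \S\ref{imagproof} all colours are real. In this section we fix $i$ and write $M=M_i$, $A=A_i$, and so on. For $b\in j\ne i$ put $k_b=-c_{ji}$.

Let $\Omega$ be a closed disc centred at $0$. Let $\CG$ be the group of holomorphic maps from a neighbourhood of $\Omega$ to $SL_2$. Let $\W_\Omega$ be the disjoint union, over all values of $v_i$, of the parts of the slices where every $w_a$ is interior to $\Omega$.

Suppose that $p\in\W_\Omega$, that $g,h\in\CG$, and that $(gMh)_{22}$ has no zero on $\partial\Omega$. By Weierstrass preparation and division there are a unique upper triangular $\beta\in\CG$ and a unique lower unipotent $\theta\in\CG$ such that $M'=\beta gMh\theta$ is reduced and $A'$ has its roots in $\Omega$. For $b\notin i$ put
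\begin{equation}\label{move}
w'_b=w_b,\qquad x_b'=x_b\Bigl(\frac{(\beta gM)_{22}}{A}(w_b)\Bigr)^{k_b},\qquad y_b'=y_b\Bigl(\frac{(Mh)_{22}}{A}(w_b)\Bigr)^{k_b}.
\end{equation}

\begin{Lem}\label{transport}
The matrix $M'$ and formulas \eqref{move} extend by continuity to define a point $[g,p,h]\in\W_\Omega$ for all such triples. It is holomorphic in $(g,p,h)$ when $g,h$ vary in a holomorphic family with normal base. The construction commutes with $\chi_{\{i\}}$, and
\[
[g',[g,p,h],h']=[g'\beta g,\,p,\,h\theta h'].
\]
If $g$ is upper triangular and $h$ is lower unipotent, then $[g,p,h]=p$.
\end{Lem}

\begin{proof}
Replace $(g,h)$ by $(g_0g,hh_0)$, with constant matrices $g_0,h_0\in SL_2$ as extra parameters. For $k_b>0$ and $p\in\W^\bullet$ the matrix $M(w_b)$ has rank one, so locally it is a product $\xi\eta$ of a column and a row. The two ratios in \eqref{move} are then $(\beta g\xi)_2/\xi_2$ and $(\eta h)_2/\eta_2$. Their product is $A'(w_b)/A(w_b)$, so \eqref{xy} is preserved. The formulas therefore define a holomorphic map on a dense open set.

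The source is normal and the slices are affine, so it suffices to extend the map outside codimension two. Because of the parameters $g_0,h_0$ we may assume the following:
\begin{itemize}
\item $p\in\W^\bullet$;
\item $A',B',C'$ have no common root;
\item if $p$ lies over a wall not involving the colour $i$, then $A'$ does not vanish at the point $\zeta\in\BC$ where that collision takes place.
\end{itemize}
By factorization we can treat each point $\zeta$ of the new configuration separately. At a collision as in the third item, \eqref{move} multiplies the coordinates by values of nonvanishing holomorphic functions. This preserves the charts.

At any other $\zeta$ we find indices of colour $i$ together with at most one further object, which is either the origin or a single index $b\notin i$. In the latter case the charts (b) show that $x_b$ and $y_b$ equal $\xi_2^{k_b}$ and $\eta_2^{k_b}$ up to units; if $k_b=0$ they are units. By \eqref{move} the same holds for $x_b',y_b'$ and $M'(w_b)$. Suppose $(C',A')(\zeta)\ne0$. Then $x_b'$ is a unit, and we get a holomorphic map to $\Spec\CA_0$ for an order in which $i$ comes first, hence to the slice. If $(B',A')(\zeta)\ne0$, exchange $x$ and $y$. This gives the extension. The remaining assertions hold at generic points by \eqref{move}, hence everywhere.
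\end{proof}

\begin{Lem}\label{mprop}
(1) The maps $(h,p)\mapsto h\cdot_ip$ and $(p,h)\mapsto p\cdot_ih$ are morphisms. Right multiplication of colour $j$ commutes with shifts, and with left multiplication of any colour $i\ne j$.

(2) On $\CZ^n\times\{B_i=0\}$ left multiplication is injective, and the function $B_i/A_i$ of $h\cdot_ip$ is the function $B/A$ of $h$. The same holds for right multiplication with $C$ in place of $B$.

(3) Let $p\in\R^{\la'}_{\mu'}$, and let $\bh$ be as in \S\ref{mult}. Then $q(z^\la\bh p)$ is obtained from $q(z^\la\bh\one)$ by adding the points $w_a(p)$ by means of $\delta$. In particular $z^\la\bh p$ and $z^\la\bh\one$ have the same functions $B_j/A_j$, and one lies in the repelling set if and only if the other does.
\end{Lem}

\begin{proof}
(1) For large $\Omega$ the two maps are $[h,p,1]$ and $[1,p,h]$. They are rational and holomorphic, hence regular. In the coordinates $(w,y)$, right multiplication does not depend on $\la$, so it commutes with shifts. For $i\ne j$, both $h\cdot_i(p\cdot_jh')$ and $(h\cdot_ip)\cdot_jh'$ have the column $h\binom{B_i}{A_i}$ and the row $(C_j,A_j)h'$. In both, the $x_b$ of any third colour is multiplied by $(A'_i/A_i)(w_b)^{k_b}$. These data determine a generic point.

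(2) The formula for $B_i/A_i$ is immediate. It determines $h$, and then $p=[h^{-1},h\cdot_ip,1]$.

(3) In the coordinates $(w,x)$, left multiplication is given by $\binom BA\mapsto h\binom BA$ and $x_b\mapsto x_b(A'/A)(w_b)^{k_b}$. These formulas are regular at the generic point of each divisor $x_c=0$, so they preserve polynomiality in $x$. Hence left multiplication descends to the spaces $Z^\al$, where the formulas show that it commutes with $\delta$. The same is true of the shift $x_a\mapsto w_a^{\la_a}x_a$. Finally, $q(p)$ lies in the zero section, so it is obtained from $q(\one)$ by $\delta$. The last assertion follows from \S\ref{zas}.
\end{proof}

\subsection{Labels}\label{labels}
Consider points with $w_b=0$ for all $b\notin i$. Write their matrices as $M=z^mM_0$, with $M_0(0)\ne0$ and $\det M_0=z^N$. Let $X$ be the variety of such points with matrix $z^m\diag(z^N,1)$. It lies in the central fibre with $v_i=m$.

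Modulo $z^N$, one row of $M_0$ is a multiple of the other. Hence $M_0=g\diag(z^N,1)h$ with $g,h\in\CG$, and locally $g,h$ can be chosen holomorphically in $M_0$. By Lemma~\ref{transport}, the variety of points with matrix $z^mM_0$ is analytically isomorphic to $X$. These varieties form a locally trivial bundle over any smooth family of matrices $M_0$.

The stabilizer of $\diag(z^N,1)$ in $\CG\times\CG$ is isomorphic to $\{g\in\CG\mid z^N\text{ divides }g_{12}\}$. It is connected, since the family $g(tz)$ joins $g$ to a constant matrix. So it preserves each irreducible component of $X$. Thus the components of all these fibres are \emph{canonically} labelled by the components $\tau$ of $X$. Left and right multiplications of colour $i$ preserve the labels.

For $\bb\in\bC(\la)_\mu$ put $\wt\bb=\mu$. Let $\ve_i(\bb)$ and $\ve_i^*(\bb)$ be the generic orders of the poles of $C_i/A_i$ and $B_i/A_i$ at $z=0$.

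\begin{Prop}\label{triples}
The set $\bC(\la)$ is in bijection with the triples $(\tau,n,l)$, where $\tau\in\bC(\la)$ is a component of one of the varieties $X$, $n\ge0$, and $0\le l\le N=\wt(\tau)_i$. For this triple
\[
\wt=\wt\tau-(n+l)\al_i,\qquad\ve_i^*=n,\qquad\ve_i=\max(l,\ n+2l-N).
\]
It lies in $\hB(\la)$ if and only if $n=0$ and $\tau\in\hB(\la)$.
\end{Prop}

\begin{proof}
Stratify $\CF^\la_\mu$ by $m$. On a stratum $M_0$ has lower right entry $z^v$, with $v=v_i-m$. It is determined by its off-diagonal entries $B_0,C_0\in\BC[z]/z^v$, subject to $B_0C_0=-z^N$. The solution set has one irreducible component for each $0\le l\le\min(v,N)$. On it, generically, $\ord B_0=l$ and $\ord C_0=\min(v,N)-l$, with the convention $\ord0=v$.

Each component has dimension $v$. For $v\le N$ it is a linear space of that dimension. For $v>N$ we choose $B_0$ with $v-l$ parameters, and then $C_0$ has $l$ free coefficients. On each component $M_0(0)\ne0$ generically: if $B_0(0)=C_0(0)=0$ and $v>0$, the constant term of the upper left entry is generically nonzero.

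By \S\ref{labels}, the $r$-dimensional components of the stratum correspond to the pairs $(\tau,l)$ with $\dim\tau=r-v$, that is, with $\tau\in\bC(\la)$. Putting $n=v-l$ gives the formulas.

The $\chi_{\{i\}}$-invariant part of $\CA^x$ is generated by $\BC[w]^\fS$ and the coefficients of $B_i$. Hence, by \eqref{tri}, $\R=\R_{\{i\}}\cap\{B_i=0\}$. The isomorphisms of \S\ref{labels} commute with $\chi_{\{i\}}$, and the last claim follows.
\end{proof}

\section{Proof of Theorem~\ref{A}: the closed family}\label{closed}

\subsection{Operators $\te_i$ and $\tf_i$}
By Lemma~\ref{mprop}(2) and \S\ref{labels}, the closure of $\CF^n\cdot_i(\tau,0,l)$ is $(\tau,n,l)$. Thus each element of $\bC(\la)$ is uniquely of the form $\overline{\CF^n\cdot_i\bb}$ with $\ve_i^*(\bb)=0$. By the symmetry $x\leftrightarrow y$, it is also uniquely of the form $\overline{\bb\cdot_i\CF^n}$ with $\ve_i(\bb)=0$, and then its $\ve_i$ equals $n$.

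Let $\tf_i$ and $\te_i$ raise and lower this last $n$ by one, with $\te_i=0$ when $n=0$. This makes $\bC(\la)$ a crystal. By Proposition~\ref{triples},
\begin{equation}\label{frule}
\tf_i(\tau,n,l)=\begin{cases}(\tau,n+1,l)&\text{if }n\ge N-l,\\(\tau,n,l+1)&\text{otherwise.}\end{cases}
\end{equation}
The subset $\hB(\la)$ is a union of strings $\{(\tau,0,l)\mid 0\le l\le N\}$. We make it a normal crystal by setting $\tf_i=0$ on it whenever $\varphi_i=0$.

Let $\mathbb B_i=\{b_i(n)\mid n\in\BZ\}$ be the elementary crystal. Here $\wt b_i(n)=-n\al_i$, $\ve_i(b_i(n))=n$, $\tf_ib_i(n)=b_i(n+1)$, and $\ve_j=-\infty$ for $j\ne i$.

\begin{Lem}\label{Psi}
Define $\Psi_i\colon\bC(\la)\to\mathbb B_i\otimes\bC(\la)$ by $(\tau,n,l)\mapsto b_i(n)\otimes(\tau,0,l)$. This map is injective, preserves $\wt$ and all $\ve_j$, and commutes with all $\te_j,\tf_j$.
\end{Lem}

\begin{proof}
For $j=i$, compare Proposition~\ref{triples} and \eqref{frule} with \S\ref{crys}. Let $j\ne i$. Left multiplication of colour $i$ preserves $\ve_j$, and right multiplication of colour $j$ preserves $\ve_i^*$. The two commute. So each component is the closure of $\CF^n\cdot_i\bb\cdot_j\CF^{n'}$ with $\ve_i^*(\bb)=\ve_j(\bb)=0$, and $\te_j,\tf_j$ change only $n'$.
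\end{proof}

Fix a sequence $i_1,i_2,\dots$ containing each colour infinitely often. Apply $\Psi_{i_1}$, then $\Psi_{i_2}$ to the last factor, and so on. After sufficiently many steps a component $\bc$ is sent to
\[
b_\bn\otimes\bc^\flat,\qquad b_\bn=b_{i_1}(n_1)\otimes\dots\otimes b_{i_k}(n_k),
\]
where all $\ve_j^*(\bc^\flat)=0$ and each colour occurs after the last nonzero $n_l$. We write $\bc=\bn\,\bc^\flat$, and call $\bn$ the \emph{string} and $\bc^\flat$ the \emph{end} of $\bc$. Then $\bc$ is the closure of the set of points $\bh p$ with $\bh\in\prod\CF^{n_l}$ and $p\in\bc^\flat$. Let $\bB(\infty)\subset\bC(0)$ be the set of components with end $\one$.

\begin{Prop}\label{Theta}
The set $\bB(\infty)$ is the connected component of $\one$ in $\bC(0)$, and $\one$ is its only element killed by all $\te_j$. The map
\[
\Theta\colon\bB(\infty)\otimes\hB(\la)\to\bC(\la),\qquad\bn\one\otimes\bb'\mapsto\bn\bb',
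\]
is well defined, preserves $\wt$ and all $\ve_j$, and commutes with all $\te_j,\tf_j$.
\end{Prop}

\begin{proof}
By \eqref{eps} we have $\ve_j(b_\bn)\ge0=\varphi_j(\one)$. Hence $\ve_j(\bn\one)=\ve_j(b_\bn)$, and whenever $\te_j$ or $\tf_j$ is nonzero on $b_\bn\otimes\one$, it acts on $b_\bn$. So $\bB(\infty)$ is stable under the operators. If $n_l$ is the last nonzero term, then $\ve_{i_l}(b_\bn)\ge n_l>0$. This proves the first claim.

A sequence $\bn$ is the string of a component with end $\bb'$ exactly when, for each $l$, the polynomial $B_{i_l}$ vanishes on $\CF^{n_{l+1}}\cdots\CF^{n_k}\bb'$. For $\bb'\in\hB(\la)$ this is the same condition as for $\one$, by Lemma~\ref{mprop}(3). Thus $\Theta$ is well defined. By Lemma~\ref{Psi}, the operators act on $\bn\bb'$ as on $b_\bn\otimes\bb'$. Here $\tf_j$ acts on $\bb'$ only if $\varphi_j(\bb')>\ve_j(b_\bn)\ge0$, and then $\tf_j\bb'\in\hB(\la)$. This proves the second claim.
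\end{proof}

\subsection{Shifts}\label{shifts}
For $\bc\in\bC(\la')$ let $s_\la\bc$ be the closure of $z^\la\bc$ if it has dimension $\dim\bc$, and $0$ otherwise. Suppose $\ve_i(\bc)=0$. By Lemma~\ref{mprop}, the set $z^\la(\bc\cdot_i\CF^n)=(z^\la\bc)\cdot_i\CF^n$ has dimension $\dim z^\la\bc+n$. So on each connected component of $\bC(\la')$ the map $s_\la$ either vanishes identically or vanishes nowhere. In the second case it preserves $\ve_i$ and commutes with $\te_i,\tf_i$.

Since $s_\la\one=\one_\la$, the map $s_\la$ sends $\bB(\infty)$ onto the connected component $\bC^\circ(\la)$ of $\one_\la$. It is injective, by induction on $r$ using the $\te_i$. The same induction and Lemma~\ref{mprop}(2) show that $z^\la$ is generically injective on each element of $\bB(\infty)$. The map $\bh\mapsto\bh\one$ attached to a string is injective by the same lemma.

Put $\bB^\circ(\la)=\bC^\circ(\la)\cap\hB(\la)$. This is the connected component of $\one_\la$ in $\hB(\la)$, and it is a normal crystal of highest weight $\la$. By the previous paragraph, the presentations of $\bb\in\bB^\circ(\la)$ are exactly the strings of $s_\la^{-1}\bb$ for the various sequences of colours. Moreover
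\begin{equation}\label{crit}
\bB^\circ(\la)=\{\bc\in\bC^\circ(\la)\mid\ve_j^*(\bc)=0\text{ for all }j\}.
\end{equation}
Indeed, the operators $\te_i$ preserve the right-hand side and lead from any of its elements to $\one_\la$. By Proposition~\ref{triples}, these steps do not affect membership in $\hB(\la)$.

\begin{Prop}\label{retr}
Theorem~\ref{A}(2) holds for the crystals $\bB^\circ(\la)$.
\end{Prop}

\begin{proof}
By Lemma~\ref{mprop}(3), $\kappa$ maps $\bb\times\R^{\la'}_{\mu'}$ to the repelling set. By definition
\[
\bp(\bb\otimes\bb')=s_\la\Theta(s_\la^{-1}\bb\otimes\bb')\in\hB(\la+\la')\cup\{0\}.
\]
The rule for $\te_i$ on a tensor product uses only $\ve_i$ of the first factor, and not its weight. So, by Proposition~\ref{Theta} and \S\ref{shifts}, on each connected component $\bp$ either vanishes, or is nowhere zero, preserves $\wt,\ve_i$ and commutes with $\te_i$. Both crystals are normal, so $\bp$ also commutes with $\tf_i$. Clearly $\bp(\one_\la\otimes\one_{\la'})=\one_{\la+\la'}$.

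Any other element killed by all $\te_i$ has the form $\bb\otimes\one_{\la'}$, with $\bb=s_\la(\bn\one)\ne\one_\la$. The component $\bc=\bn\one_{\la'}$ has all $\ve_j=0$ and is obtained from $\one_{\la'}$ by left multiplications. By \eqref{crit} with $x$ and $y$ exchanged, $\bc$ lies in the \emph{attracting} set. Hence so does $z^\la\bc$. But $z^\la\bc$ also lies in the repelling set and in the central fibre. The slice is affine, so $z^\la\bc$ is the fixed point, and $\bp(\bb\otimes\one_{\la'})=0$.

Thus $\bp$ is nonzero on exactly one connected component, and that component has a unique highest element. It maps onto $\bB^\circ(\la+\la')$, and injectively by induction on $r$. Such a map of crystals is unique. So $\bp$ does not depend on the sequence of colours, and hence not on the presentations.
\end{proof}

\section{Proof of Theorem~\ref{A}: components of the repelling set}\label{rigid}

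We now show that $\bB^\circ(\la)=\bB(\la)$. Fix $i$ and put
\[
h(s,t)=\begin{pmatrix}0&-t\\t^{-1}&z-s\end{pmatrix}\in\CZ^1,\qquad\CP_\mu=\W^\la_{\mu+\al_i}\times\BA^2_{s,t},\qquad\partial=\{t=0\}\subset\CP_\mu.
\]

\begin{Lem}\label{bdry}
(1) The map $(p,s,t)\mapsto p\cdot_ih(s,t)$ identifies $\CP_\mu\setminus\partial$ with the open set $\{\sy_i\ne0\}\subset\W^\la_\mu$, and $\sy_i=1/t$.

(2) Near a generic point of $\partial$, the functions $(w,x)$ of $\W^\la_\mu$ are local coordinates on $\CP_\mu$, and $\partial$ is given by $x_a=0$ for one index $a\in i$. On $\partial$ the other coordinates are those of $p$, while $w_a=s$ and $x_a/t=-\Delta_i(s)/A_i(s)^2$, computed at $p$.

(3) The closure of $\R^\la_\mu\cap\{\sy_i\ne0\}$ meets $\partial$ inside $\R^\la_{\mu+\al_i}\times\BA^1$.

(4) For $\bb\in\hB(\la)_\mu$ let $e_i\bb$ be the divisor of $t$ on the closure of $\bb\cap\{\sy_i\ne0\}$ in $\CP_\mu$. It is a nonnegative combination of elements of $\hB(\la)_{\mu+\al_i}$. If $\ve_i(\bb)=l$, it equals $l\,\te_i\bb$ plus components with $\ve_i<l-1$.
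\end{Lem}

\begin{proof}
(1) The new bottom row is $(C',A')=(A/t,\ (z-s)A-tC)$. Conversely, given $p'$ with $\sy_i\ne0$, division with remainder recovers $(s,t)$. The inverse map is $p=[1,p',h(s,t)^{-1}]$.

(2) Modulo polynomials, $B'/A'=B/A-t\Delta_i/(AA')$, and the $x_b$ of other colours do not change. Now take residues.

(3) By (2) and normality, $q$ extends to $\CP_\mu$, and on $\partial$ it equals $\delta(q(p),s)$. Apply \S\ref{zas}.

(4) On the divisor, $(z-s)A$ is a power of $z$. So it lies in $\CF^\la_{\mu+\al_i}\times\{0\}$, and (3) gives the first claim. If $l=0$, then $\sy_i$ vanishes on $\bb$ and $e_i\bb=0$.

Let $\bb=(\tau,0,l)$ with $l>0$, and let $m,N$ be as in \S\ref{labels}. The closure of $\bb$ lies over the irreducible variety
\[
Q=\{(C_0,s,t)\mid\deg C_0\le l-2,\ s^l+tC_0(s)=0\}.
\]
Namely, $p$ has matrix $z^mM_0$, where $M_0$ is the reduced matrix of determinant $z^N$ with bottom row $(C_0,A_0)$, $A_0=(z^l+tC_0)/(z-s)$, and $B_0\equiv tz^{N-l}\pmod{A_0}$. Over the smooth points of $Q$ with $M_0(0)\ne0$, the closure of $\bb$ is the locally trivial bundle with fibre $\tau$, by \S\ref{labels}. This open set contains the generic point of $\{s=t=0\}$, where $t$ vanishes to order $l$. That contributes $l\,(\tau,0,l-1)$. On any other component of the divisor $M_0(0)=0$, so $\ve_i<l-1$.
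\end{proof}

\begin{Lem}
We have $\bB^\circ(\la)\subset\bB(\la)$.
\end{Lem}

\begin{proof}
Use induction on $r$; the case $r=0$ is clear. Suppose that $\bb\in\bB^\circ(\la)_\mu$ is properly contained in a closed irreducible $Y\subset\R^\la_\mu$. Choose $i$ with $\ve_i(\bb)>0$. By Lemma~\ref{bdry}, the closure of $Y\cap\{\sy_i\ne0\}$ meets $\partial$ in a subset of $\R^\la_{\mu+\al_i}\times\BA^1$ which has pure dimension at least $r$ and contains $\te_i\bb\times\{0\}$. By induction $\te_i\bb$ is a component of $\R^\la_{\mu+\al_i}$, so this subset contains $\te_i\bb\times\BA^1$.

Near a point of it with $s\ne0$, the points of $Y$ have an index $a\in i$ with $w_a$ close to $s$, hence nonzero and different from all other $w_b$. Then $x_a\ne0$ by \eqref{xy}. This contradicts $B_i=0$.
\end{proof}

\begin{Lem}\label{ends}
Every $\bb\in\hB(\la)$ has the form $s_\la(\bn\ba)$ with $\ba\in\hB(0)$.
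\end{Lem}

\begin{proof}
Let $\fa\subset\CA^y$ be the ideal of elements all of whose exponents are strictly positive vectors. For $g\in\fa$ we have $\CA^y[g^{-1}]=\CA^\la_{\la-\al}[g^{-1}]$ for every $\la$. Call a component \emph{positive} if $\fa$ does not vanish on it. We proceed in three steps.

\emph{Step 1: $\bb=s_\la\bc$ with $\bc\in\bC(0)$ positive.} If $\ga_-\ne0$, then $\sm_\ga=\sm_{\ga_+}\sm_{\ga_-}$ is the symbol of a function vanishing on $\R$. So the chambers of $\bb$ lie in the positive orthant. They contain strictly positive vectors, so $\bb$ is positive by Proposition~\ref{lead}. The map $z^\la\colon\W^0_{-\al}\to\W^\la_{\la-\al}$ is an isomorphism outside $V(\fa)$, which gives $\bc$.

\emph{Step 2: if a component $\overline{\CF^n\cdot_i\bc'}\in\bC(0)$ is positive, so is $\bc'$.} Let $\CA'\supset\CA^y$ be the subalgebra of elements polynomial in the $y_b$ with $b\notin i$. Left multiplication of colour $i$ fixes these variables and transforms $M_i$ independently of them. So it descends to $\Spec\CA'$. A positive component keeps its dimension in $\Spec\CA'$. Hence so does $\bc'$.

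The closure of the image of $\bc'$ therefore has a chamber. Take $\ga$ in its interior, so that $\ga_b>0$ for $b\notin i$. Replace every nonpositive $\ga_a$, $a\in i$, by the same small positive rational number. The vector stays in the chamber, because for highest weight $0$ there are no hyperplanes $\ga_a=0$. So the chamber contains a strictly positive lattice vector, and $\bc'$ is positive.

It follows that the end $\ba$ of $\bc$ is positive. All $\sx_i$ vanish on $\ba$.

\emph{Step 3: $\ba$ lies in the repelling set.} Let $Y$ be the closure of its image in $\Spec\CA^y$. Suppose that a chamber of $Y$ has a facet in a hyperplane $\ga_a=0$. Then $a$ is the last index of its colour $i$. Let $1_a$ be the corresponding unit vector. Take a lattice point $\ga$ of the facet with all other coordinates large, and $g\in\fa$ with symbol $\sm_{\ga+1_a}$. The function $g\sx_i$ lies in $\CA^y$ and has symbol $\pm\sm_{\ga+1_a}\sm_{-1_a}=\pm\sm_\ga$. So it does not vanish on $Y$, although $\sx_i$ vanishes on $\ba$. This is a contradiction.

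The degeneration of $Y\cap V(\fa)$ lies in the toric varieties of the faces contained in coordinate hyperplanes. So $Y\cap V(\fa)$ has codimension at least two in $Y$. Every regular function on the slice is regular on $Y\setminus V(\fa)$, hence integral over $\BC[Y]$. That ring is nonnegatively graded by the degree in $y$. Thus all functions of negative degree vanish on $\ba$.
\end{proof}

\subsection{End of the proof for real colours}
Let $\bb=s_\la(\bn\ba)$ be as in Lemma~\ref{ends}. If $\ba=\one$, then $\bb\in\bB^\circ(\la)$.

Suppose $\ba\ne\one$. On slices of highest weight $0$, translation of all $w_a$ by $s\in\BC$ is a $T$-equivariant automorphism $p\mapsto p_s$. Consider the irreducible set of points $z^\la\bh p_s$ with $\bh\in\prod\CF^{n_l}$, $p\in\ba$, $s\in\BC$. By Lemma~\ref{mprop}(3), membership of such a point in $\R^\la_\mu$ does not depend on $s$. So the whole set lies in $\R^\la_\mu$. Its closure contains $\bb$, and by the same lemma it is not contained in the central fibre. Hence $\bb\notin\bB(\la)$.

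We conclude that $\bB(\la)=\bB^\circ(\la)$. With Proposition~\ref{retr} this proves Theorem~\ref{A} for generalized Cartan matrices. The assertion about symmetrizable matrices is checked in \S\ref{fixed}.

\subsection{Imaginary colours}\label{imagproof}
Let $\tilde\bB(\la)$ be the crystal of the generalized Cartan matrix of \S\ref{imag}. Then $\bB(\la)$ consists of its elements in which each copy of an imaginary colour is used at most once, taken up to permutation of the copies. The operators of real colours descend to $\bB(\la)$.

For imaginary $i$ put $\tf_i[\bb]=[\tf_a\bb]$, where $a$ is an unused copy of $i$. We have $\ve_a(\bb)=0$ and $\varphi_a(\bb)=\wt[\bb]_i$. So $\tf_i[\bb]\ne0$ iff $\wt[\bb]_i>0$.

We must check that $\tf_i$ is injective where it is nonzero. It suffices to treat the case $\tf_a\bb=\tf_b\bb'=\bc$ for two different copies $a,b$ of $i$. Then neither $y_a$ nor $y_b$ vanishes on $\bc$. If $c_{ii}<0$, the function $y_ay_b/(w_a-w_b)$ is regular, so $y_ay_b$ vanishes on the central fibre, a contradiction. If $c_{ii}=0$, the right multiplications of colours $a$ and $b$ commute, and each preserves the row $(C,A)$ of the other. Hence $\bc=\tf_a\tf_b\bc'=\tf_b\tf_a\bc'$, where $\bc'$ uses neither copy. The transposition $(a\,b)$ then takes $\bb$ to $\bb'$.

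Thus $\bB(\la)$ is a normal crystal generated by $\one_\la$. In the same way $\bB(\la)\otimes\bB(\la')$ is obtained from $\tilde\bB(\la)\otimes\tilde\bB(\la')$, since the tensor rule for an unused copy is the rule for $\tf_i$. The retraction upstairs is unique, so it commutes with permutations of the copies and descends to a retraction. This is the map $\bp$, because finite quotients preserve dimension. \qed

\section{Proof of Theorem~\ref{B}}\label{lie}

\subsection{Operators $f_j$}
We first work in the span of $\hB(\la)$, where $e_i$ is defined by Lemma~\ref{bdry}(4). The slice $\W^0_{-\al_j}$ has coordinates $(w,x)$ with $x\ne0$. For $\bb\in\hB(\la)_\mu$ let $Y(\bb)\subset\W^\la_{\mu-\al_j}$ be the closure of the image of $\bb\times\{w\ne0\}$ under factorization. It has dimension $r+2$, and this image is exactly its part over $w\ne0$.

The functions $w=\sum_{a\in j}w_a$ and $x=\sx_j$ are regular on $Y(\bb)$. On $Y(\bb)$ the map $q$ is obtained from $(w,x)\in Z^{\al_j}$ by $\delta$. Hence the zero set of $x$ lies in $\CF\cap\R$. We define
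\[
f_j\bb=\dv_{Y(\bb)}(x).
\]

\begin{Lem}
We have $[e_i,f_j]\bb=\delta_{ij}\,\mu_i\,\bb$.
\end{Lem}

\begin{proof}
First we note that factorization extends to a neighbourhood of $\partial$, if the factor containing the point $s$ is replaced by its space $\CP$. Indeed, let $\sy_i'$ be the function $\sy_i$ of that factor. By Lemma~\ref{bdry}(2) and \eqref{xy}, the function $t\sy_i'$ is regular, and its restriction to $\partial$ is a unit. So off $\partial$ the two spaces agree near $\partial$. At generic points of $\partial$ they have the same coordinates $(w,x)$. By normality the identification and its inverse extend across $\partial$, and on $\partial$ they restrict to factorization.

Let $\bar Y$ be the closure of $Y(\bb)\cap\{\sy_i\ne0\}$ in $\CP_{\mu-\al_j}$. The locus $t=w=0$ in $\bar Y$ lies in a central fibre of dimension $r$. So $\dv(t)$ can be computed over $w\ne0$, by factorization. There either $s=0$, which contributes the cycle $Y(e_i\bb)$, or $i=j$ and $s=w$, which contributes $D=\bb\times\BA^1$ with multiplicity one. On $D$ we have $x/t=-w^{\mu_i}$ by Lemma~\ref{bdry}(2). Thus on $\bar Y$
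\[
\dv(t)=Y(e_i\bb)+\delta_{ij}D,\qquad\dv(x)=\overline{f_j\bb}+\delta_{ij}D.
\]
The tame symbols of two rational functions on a normal variety satisfy
\[
\sum_V\dv_V\bigl(x^{\ord_Vt}\,t^{-\ord_Vx}\bigr)=0,
\]
where $V$ runs over the prime divisors \cite[\S3]{Ro}. Apply this on the normalization of $\bar Y$ and push forward. We get $f_je_i\bb-e_if_j\bb+\delta_{ij}\mu_i\bb=0$.
\end{proof}

\subsection{The module}
On the repelling set $A_i$ divides $\Delta_i$. Hence the span of $\bigcup_n\hB(\la)_{\mu+n\al_i}$ is a finite-dimensional $\mathfrak{sl}_2$-module. In the space of linear maps between two such modules, $e_j$ is a lowest weight vector of weight $c_{ij}$ for $j\ne i$. This gives the Serre relations for the $e$'s, and those for the $f$'s follow likewise. So $\BC\hB(\la)$ is an integrable $\fg$-module.

Let $K$ be the space of vectors $v$ such that $\one_\la$ has coefficient zero in $uv$ for every monomial $u$ in the $e_i$. It is a submodule. By positivity, if an effective cycle lies in $K$, so do all its components. Hence the set $\mathbf K=K\cap\hB(\la)$ spans a submodule.

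By Lemma~\ref{bdry}(4), $\mathbf K$ is stable under the $\te_i$, so it meets each $i$-string in an upper segment. The trace of $\check\al_i$ on a finite-dimensional $\mathfrak{sl}_2$-module is zero, while a proper nonempty upper segment contributes a positive amount. So $\mathbf K$ is a union of connected components of $\hB(\la)$. It does not contain $\one_\la$. It contains every other highest element, since such an element is killed by all $e_i$. Therefore $\mathbf K=\hB(\la)\setminus\bB(\la)$.

The quotient by the span of $\mathbf K$ has the perfect basis $\bB(\la)$. By perfectness $\ker e_i$ is spanned by the $\bb$ with $\ve_i(\bb)=0$, so $\bigcap\ker e_i=\BC\one_\la$. The contragredient dual is thus generated by its highest vector, and is a quotient of $V^{\max}(\la)$. Its character is given by the Weyl--Kac formula, by Theorem~\ref{A} and \S\ref{crys}. So is the character of $V^{\max}(\la)$, for any generalized Cartan matrix \cite[Theorem 8.3.1]{Ku}. Hence the two modules coincide. \qed

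\section{Proof of Theorem~\ref{C}}\label{levi}
Until \S\ref{fail} the matrix is symmetrizable, and $d_a=d_i$ for $a\in i$. If there are imaginary colours, we make all computations in coordinates on the cover from \S\ref{imag} and then take $\Sigma$-invariants.

\subsection{Fixed points}\label{fixed}
The vector $d=(d_a)$ lies on all the hyperplanes $k_{ab}\ga_a=k_{ba}\ga_b$. So on a slice of highest weight $0$ the functions $\sm_{d}$ and $\sm_{-d}$ are regular and mutually inverse. Their $\chi_J$-weight is nonzero as soon as a colour outside $J$ occurs. By factorization, at a $\chi_J$-fixed point all $w_a$ of colours outside $J$ vanish. For $J=\emptyset$ this gives $\R^\la_\mu\subset\CF^\la_\mu$, which completes Theorem~\ref{A}(1).

Suppose that $z^\nu\in\W^\la_\nu$ exists, that $\nu$ is $J$-dominant, and that $\nu-\mu\in\sum_{j\in J}\BZ_{\ge0}\al_j$. Consider the image under factorization of $\{z^\nu\}$ times the generic part of $\W^0_{\mu-\nu}$. The coordinates of the nonzero points satisfy relation \eqref{xy} for $\W^\nu_{\mu,J}$. Restriction of $\CA^x$ to this set is an iterate of $\delta^*$, so its image is the algebra $\CA^x$ of $\W^\nu_{\mu,J}$. The same holds for $\CA^y$, because $z^\nu$ is the only fixed point in its fibre. By \eqref{tri} we obtain a closed embedding $\imath_\nu$. After passing to quotients by symmetric groups it becomes finite and birational onto its image.

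\subsection{Poisson structure}
Using $d_ak_{ab}=d_bk_{ba}$, one checks that for any order of the colours
\[
\tfrac12\sum_ad_a\,d\log(y_a/x_a)\wedge dw_a=\sum_ad_a\,d\log u_a\wedge dw_a.
\]
The right-hand side is a combination, with nonzero coefficients, of the standard symplectic forms on the factors of $\Spec\CA_0$. The left-hand side changes sign under $x\leftrightarrow y$. So this form is symplectic on $\W^\bullet$. By normality $\CA$ is a Poisson algebra, with $\{u_a,w_b\}=\delta_{ab}u_a/d_a$ and $\{u_a,u_b\}=\{w_a,w_b\}=0$. The same formulas give the induced bracket on $\gr\CA$.

\begin{Lem}\label{half}
If $Y\subset\W$ is a closed Poisson subvariety, then $2\dim(Y\cap\CF)\le\dim Y$.
\end{Lem}

\begin{proof}
Let $n=\dim(Y\cap\CF)$. The degeneration $Y_0$ is Poisson, and it meets the toric central fibre in dimension at least $n$. So there are a point $p\in Y_0$ and $n$ linearly independent vectors $\ga$ with $\sm_\ga(p)\ne0$. For these $\ga$ the functions $\ell_\ga=\sum\ga_aw_a$ are regular at $p$, since $\ell_\ga\sm_\ga\in\gr\CA$. They Poisson commute, and
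\[
\{\sm_\ga,\ell_{\ga'}\}=\Bigl(\sum_a\ga_a\ga'_a/d_a\Bigr)\sm_\ga.
\]
The form in parentheses is positive definite. So the bracket has rank at least $2n$ at $p$, and $\dim Y_0\ge2n$.
\end{proof}

\begin{Lem}\label{stalk}
The space $H^*_c(\R^\la_\mu,\IC)$ lies in degree $0$ and has dimension $\dim V(\la)_\mu$.
\end{Lem}

\begin{proof}
By normality there is a triangle $\BQ[2r]\to\IC\to\mathcal Q$, with $\mathcal Q=\tau_{>-2r}\IC$. For $m<2r$, the closure of the support of $\mathcal H^{-m}\IC$ has dimension less than $m$. It is invariant under local Hamiltonian flows, hence Poisson. By Lemma~\ref{half}, $H^k_c(\R,\mathcal Q)=0$ for $k\ge0$. So $H^{k}_c(\R,\IC)=0$ for $k>0$, and the map
\begin{equation}\label{top}
H^{2r}_c(\R\cap\CF,\BQ)\longrightarrow H^0_c(\R\cap\CF,\IC)
\end{equation}
is surjective.

It is also injective, by weights \cite{Sa}. The complex $\mathcal Q$ has weights at most $2r$, as one sees on stalks. So $H^{-1}_c(\R\cap\CF,\mathcal Q)$ has weights less than $2r$, while the source of \eqref{top} is pure of weight $2r$.

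By Braden's theorem \cite[Theorem 1]{Br}, $H^k_c(\R,\IC)$ is dual to $H_c^{-k}$ of the attracting set. By the symmetry $x\leftrightarrow y$ it vanishes for $k<0$. The dimension is therefore $|\bB(\la)_\mu|$, which equals $\dim V(\la)_\mu$ by Theorem~\ref{A} and \S\ref{crys}.
\end{proof}

We work with $K_\mu=\pi_!\iota^*\IC(\W^\la_\mu)$, the Verdier dual of the complex in Theorem~\ref{C}. By \cite[Theorem 2]{Br} it is a direct sum of shifted simple perverse sheaves. Let $N_\mu$ be the graded multiplicity space of the skyscraper sheaf at $z^\mu$; it is zero if $z^\mu$ does not exist.

\begin{Lem}\label{sky}
A simple summand of $K_\mu$ supported in $\CF^\la_\mu$ is supported at $z^\mu$. If $N_\mu\ne0$, then $\mu$ is $J$-dominant.
\end{Lem}

\begin{proof}
By the contraction principle \cite{Br}, $K_\mu$ is the $!$-restriction of $\iota^*\IC$ to the fixed locus. It is therefore preserved by the local Hamiltonian flows of $\chi_J$-invariant functions. So is the support $S$ of each simple summand.

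Suppose $S\subset\CF$, and let $f$ be a $T$-eigenfunction of nonzero weight. If $f$ is not $\chi_J$-invariant, it vanishes on the fixed locus. Otherwise $\{f,\sum_{a\in j}w_a\}$ vanishes on $S$ for all $j$, and for some $j$ this bracket is a nonzero multiple of $f$. So $S$ is fixed pointwise by $T$, and $S=\{z^\mu\}$.

Let $j\in J$ be real. We have $\{x_a,y_b\}=0$ for distinct $a,b\in j$, and $\{x_a,w_a^ny_a\}=-d_j^{-1}\partial_{w_a}(w_a^nx_ay_a)$. Hence
\[
\Bigl\{\sx_j,\sum_{a\in j}w_a^ny_a\Bigr\}=d_j^{-1}\sum_{a\in j}\operatorname{Res}_{z=w_a}\frac{z^n\Delta_j}{A_j^2}\,dz\qquad(n\ge0).
\]
If $N_\mu\ne0$, the flow of $\sx_j$ fixes $z^\mu$, so these functions vanish there. At that point $\Delta_j/A_j^2=z^{\mu_j}$, so $\mu_j\ge0$. For imaginary $j$ this inequality is automatic.
\end{proof}

\subsection{Proof of part (1)}
For $\nu\in\mu+\sum_{j\in J}\BZ_{\ge0}\al_j$ let $\Xi_\nu\subset\W^\la_\mu$ be the locus where the nonzero $w_a$ have total degree $\nu-\mu$. By \S\ref{fixed} these loci cover the fixed locus of $\chi_J$.

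Consider the factorization map from $U\subset\W^\la_\nu\times\W^0_{\mu-\nu}$. The preimage of $\Xi_\nu$ is $U\cap(\CF^\la_\nu\times\W^0_{\mu-\nu})$, and it maps isomorphically onto $\Xi_\nu$. Since $\chi_J$ acts trivially on the second factor, the pullback of $K_\mu$ is $K_\nu\boxtimes\IC$. By Lemma~\ref{sky}, the summands of this pullback that are supported over $\Xi_\nu$ add up to $N_\nu\otimes(\BQ_{z^\nu}\boxtimes\IC)$. A simple perverse sheaf is determined by its generic part, so
\[
K_\mu\simeq\bigoplus_\nu N_\nu\otimes(\imath_\nu)_*\IC(\W^\nu_{\mu,J}).
\]
By \eqref{tri} we have $\R=\pi^{-1}(\R\cap\W^{\chi_J})$. Base change gives
\[
H^*_c(\R^\la_\mu,\IC)\simeq\bigoplus_\nu N_\nu\otimes H^*_c(\R^\nu_{\mu,J},\IC).
\]
Apply Lemma~\ref{stalk} to $I$ and to $J$. The term $\nu=\mu$ shows that each $N_\mu$ lies in degree $0$, so $K_\mu$ is perverse. Moreover $\dim V(\la)_\mu=\sum_\nu\dim N_\nu\cdot\dim V_J(\nu)_\mu$ for all $\mu$. These equations are unitriangular, so $\dim N_\nu=n_\nu$. The answer is Verdier self-dual, and part (1) follows.

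\subsection{Proof of part (2)}\label{fail}
A non-symmetrizable matrix has a cycle of distinct colours $1,\dots,n$, with indices taken modulo $n$, such that $\prod k_{l,l+1}>\prod k_{l+1,l}>0$. Take $\la=0$ and $\mu=-\al_1-\dots-\al_n$. Then $\CA=\gr\CA$.

The inequalities $k_{l,l+1}\ga_l\ge k_{l+1,l}\ga_{l+1}$ define a cone with nonempty interior. Going round the cycle shows that they force all $\ga_l\ge0$. Hence any chamber in this cone gives an element of $\hB(0)_\mu$, and the source of \eqref{top} is nonzero. The proof that \eqref{top} is injective did not use symmetrizability. So $\mathcal H^0(K_\mu)$ has a nonzero stalk at $z^\mu$. The same holds at all translates of $z^\mu$, and these form a curve. This violates the support condition for perverse sheaves. Thus neither $K_\mu$ nor its dual is perverse. \qed

\end{document}
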